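\documentclass[12pt]{amsart}
\usepackage{a4}
\usepackage{amsthm, amsfonts, amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}

\numberwithin{equation}{section}

\title{An improved bound for the sum-product problem with three sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We obtain a power saving in Elekes' sum-product inequality: for each $\delta>0$ there is a $c>0$ such that all finite sets $A,B,C \subset \mathbb C$ with $|B|,|C| \geq |A|^{\delta}>1$ satisfy
$$|A+B||AC| \gg_{\delta} |A|^{\frac{3}{2}+c}|B|^{\frac 12}|C|^{\frac 12}.$$
\end{abstract}
\maketitle

\section{Introduction}

For finite sets $A,B$ and $C$ of complex numbers, write
$$A+B:=\{a+b:a \in A, b \in B\},\qquad AC:=\{ac:a \in A, c \in C\}.$$
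The sum-product problem of Erd\H{o}s and Szemer\'{e}di asks how small $A+A$ and $AA$ can be at the same time. In its most general form, the problem allows the sets that are added to and multiplied with $A$ to be arbitrary. The basic result here was proved for real sets by Elekes' argument \cite{elekes} with the Szemer\'{e}di-Trotter Theorem, and for complex sets by Solymosi \cite{soly1}.

\begin{theorem} \label{thm:old}
Let $A,B,C \subset \mathbb C$ be finite and non-empty, with $0 \notin A \cup C$. Then
\begin{equation}
|A+B||AC| \gg |A|^{3/2}|B|^{1/2}|C|^{1/2}.
\label{elekes}
\end{equation}
In particular, if all three sets have size $n$, then $\max\{|A+B|,|AC|\} \gg n^{5/4}$.
\end{theorem}

The exponent $5/4$ has been raised many times for sets which are related to one another. For $A=B=C \subset \mathbb R$, Solymosi \cite{soly2} reached $4/3-o(1)$, Konyagin and Shkredov \cite{KS} passed this value, and Jia and Shen \cite{JS} have recently obtained $1.338794$. The true exponent over the reals is now known to be less than $2$, by work of Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ}. Stevens and Warren \cite{SW} and Zhi \cite{zhi} allow two different sets; the latter proves that $|A+B||f(A)+g(B)| \geq (|A||B|)^{75/58-o(1)}$ for strictly convex or concave functions $f$ and $g$.

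All of these arguments need information about both the additive and the multiplicative (or convex) behaviour of every set involved. With three unrelated sets, nothing is known about products with $B$ or sums with $C$. What remains available is the asymmetric sum-product theorem of Bourgain \cite{bourgain}, Shkredov \cite{shkredov} and Murphy \cite{murphy}, which gives $\max\{|A+B|,|AC|\} \gg |A|^{1+c}$ for a small $c=c(\delta)$ when $|B|,|C| \geq |A|^{\delta}$. This beats \eqref{elekes} only if $|B||C|$ is not much larger than $|A|$. For three sets of equal size, we are not aware of any earlier improvement to the exponent in \eqref{elekes}.

There are two situations in which \eqref{elekes} cannot be improved. If $A=B$ is an arithmetic progression then it is sharp up to a factor $O(|C|^{1/2})$, and if $A=C$ is a geometric progression then it is sharp up to a factor $O(|B|^{1/2})$. So there is no power saving when $B$ or $C$ has size $|A|^{o(1)}$. We show that there is one in every other case.

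\begin{theorem} \label{thm:main}
For every $\delta>0$ there is a $c>0$ with the following property. If $A,B,C \subset \mathbb C$ are finite and $|B|,|C| \geq |A|^{\delta}>1$, then
$$|A+B||AC| \gg_{\delta} |A|^{\frac{3}{2}+c}|B|^{\frac 12}|C|^{\frac 12}.$$
In particular, there is an absolute constant $c>0$ such that any three sets of size $n$ satisfy
$$|A+B||AC| \gg n^{\frac 52+c}, \qquad \max\{|A+B|,|AC|\} \gg n^{\frac 54+\frac c2}.$$
\end{theorem}

Theorem \ref{thm:main} decides when the exponents in Elekes' inequality can be improved, but it does not find the best exponents. The constant $c$ given by the proof is very small and we have not computed it. For sets of equal size, the examples above show only that $5/2+c$ cannot exceed $3$.

\subsection{Sketch of the proof of Theorem \ref{thm:main}}
We start from a different proof of \eqref{elekes}, and then examine when it can be tight. Take $|A|=|B|=|C|=n$ for simplicity.

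As in the arguments of Solymosi \cite{soly2} and Balog \cite{balog}, we move the points of $A \times A$ along lines through the origin. The $n^3$ dilates $(ac,a'c)$ all lie in $AC \times AC$, so a typical one occurs at least $n^3/|AC|^2$ times. A typical product $(a-a')c$ therefore arises from at least this many different elements of $A-A$. On the other hand, our key lemma says that the differences $q-p$ of a set, with a typical $p$ fixed, have no multiplicative structure at all: the product $(q-p)c$ almost determines $q$. The $n$ differences with a fixed $a'$ thus belong to essentially disjoint families of size $n^3/|AC|^2$. Together with Ruzsa's triangle inequality, this gives
$$ n^{1-o(1)} \cdot \frac{n^3}{|AC|^2} \leq |A-A| \leq \frac{|A+B|^2}{n},$$
which is \eqref{elekes} up to a factor $n^{o(1)}$.

If this chain is tight, then the pairs $(a'+b,a+b)$ form a dense subset of $(A+B) \times (A+B)$. The key lemma is robust enough to be applied to this dense set, which has the same differences as before. The factor $n^{1-o(1)}$ on the left can then be replaced by $|A+B|^{1-o(1)}$. We win unless $|A+B|=n^{1+o(1)}$, and that case is ruled out by further applications of the lemma.

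Most of the work goes into the key lemma. After moving to a number field, the product formula shows that every pair of points is equally close, when closeness is summed over all places. A variance estimate then forces all of the large subsets which arise to be distributed in the same way at a typical place. This mechanism is related to Gallagher's larger sieve \cite{gallagher}, and the idea of applying it to an extremal configuration in a problem of combinatorial geometry comes from the proof of the weak pinned distance conjecture \cite{openai}. Here we use it to show that the valuation of $q-p$ is nearly independent of both the valuation of $c$ and that of $(q-p)c$, which is impossible.

\section{Notation and preliminary results}

We write $X \ll Y$, $Y \gg X$ or $X=O(Y)$ if $|X| \leq KY$ for a constant $K$, and a subscript records a parameter on which $K$ may depend. Logarithms are natural and $x_+:=\max\{x,0\}$. Shannon entropy and mutual information are denoted by $H(\cdot)$ and $I(\cdot\,;\cdot)$.

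The next lemma collects two standard sum set estimates, see \cite{tv}. The first is Ruzsa's triangle inequality. The second follows by applying Pl\"{u}nnecke's inequality repeatedly, removing the subset that it produces each time, until half of $A$ has been removed.

\begin{lemma} \label{PR}
Let $A$ and $B$ be finite non-empty subsets of an abelian group. Then $|B-B| \leq |B+B|^2/|B|$. Also, there is a set $X \subset A$ with $|X| \geq |A|/2$ and $|X+B+B| \leq 4|A+B|^2/|A|$.
\end{lemma}

For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\mathbb Q$. Put $v(x):=-\log |x|_v$ and $n_v:=[K_v:\mathbb Q_v]/[K:\mathbb Q]$. The weights $n_v$ of the archimedean places sum to $1$. For $x \in K^*$, the product formula and the definition of the Weil height read
$$\sum_v n_v v(x)=0, \qquad h(x)=\frac 12\sum_v n_v|v(x)|.$$
We need the following result of Beukers and Zagier \cite{BZ}, which also appears in \cite[Section 2]{BS}.

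\begin{theorem} \label{BZ}
There is an absolute constant $c_0>0$ for which the following holds. Let $\lambda_1,\lambda_2$ be non-zero algebraic numbers, and let $(1,1)$, $(x,y)$ and $(x',y')$ be three distinct solutions of $\lambda_1 X+\lambda_2 Y=1$ in non-zero algebraic numbers. Then
$$h(x)+h(y)+h(x')+h(y') \geq c_0.$$
\end{theorem}

For finite sets $V \subset \mathbb C$ and $Z \subset \mathbb C^*$, and for $p \in V$, define
$$r_p(w):=|\{(q,z) \in (V \setminus \{p\}) \times Z: (q-p)z=w\}|.$$
Our key lemma is proved in Section \ref{sec:key}.

\begin{lemma} \label{key}
For every $0<\eps<1$ there are $\ga>0$ and $M \geq 1$ such that, for all finite $V \subset \mathbb C$ and $Z \subset \mathbb C^*$,
$$T(V,Z):=\sum_{p \in V}\sum_w r_p(w)^{1+\ga} \leq M|V|^{2+\ga\eps}|Z|^{1+\ga\eps}.$$
\end{lemma}

It will be applied in the following form.

\begin{cor} \label{keycor}
Let $V \subset \mathbb C$ and $C \subset \mathbb C^*$ be finite. Let $(P,Q)$ be a random element of $V \times V$, and let $c$ be an independent uniform element of $C$. Write $x=Q-P$ and $\Delta=2\log|V|-H(P,Q)$. Then, for every $0<\eps<1$,
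$$I(x;xc) \geq \log|V|-\eps\log(|V||C|)-O_{\eps}(1+\Delta).$$
\end{cor}

\begin{proof}
Take $Z=C$. Put $r=r_P(xc)$ if $x \neq 0$ and $r=1$ otherwise, so that $H(Q \mid P,xc) \leq \E\log r$. The sum of $r^{\ga}$ over all possible values of $(P,Q,c)$ is at most $T(V,C)+|V||C|$. By Jensen's inequality and Lemma \ref{key},
$$H(P,Q,c)+\ga\, \E \log r \leq \log \left(2M|V|^{2+\ga\eps}|C|^{1+\ga\eps}\right).$$
Hence $\E \log r \leq \eps\log(|V||C|)+\ga^{-1}(\Delta+\log 2M)$. It remains to note that
$$I(x;xc)=I(P,Q;xc) \geq H(Q \mid P)-H(Q \mid P,xc)$$
and that $H(Q \mid P) \geq \log|V|-\Delta$.
\end{proof}

\section{Proof of main theorem}

Suppose that the theorem fails for some $\delta>0$. Then there is a sequence of triples $(A,B,C)$ with $|B|,|C| \geq |A|^{\delta}$ and
$$|B||C| \leq |A+B||AC| \leq o(1) \cdot |A|^{3/2+o(1)}|B|^{1/2}|C|^{1/2}.$$
In particular $|A| \rightarrow \infty$ and $|B||C| \leq |A|^{3+o(1)}$. Delete $0$ from $A$ and $C$, and write
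$$\alpha=\log|A|,\quad \beta=\log|B|,\quad \chi=\log|C|,\quad \sigma=\log|A+B|,\quad \tau=\log|AC|.$$
All five quantities are $O(\alpha)$. We have $\sigma,\tau \geq \alpha$ and $\beta,\chi \geq \delta\alpha-O(1)$, as well as
\begin{equation}
2\sigma+2\tau \leq 3\alpha+\beta+\chi+o(\alpha).
\label{tight}
\end{equation}

In this section, $c$ is a uniform random element of $C$, independent of the other random choices. Since $\eps$ is arbitrary in Corollary \ref{keycor}, whenever $\log|V|=O(\alpha)$ we have
\begin{equation}
H(P,Q) \geq 2\log|V|-o(\alpha) \quad \Longrightarrow \quad I(x;xc) \geq \log|V|-o(\alpha).
\label{use}
\end{equation}
Note also that
\begin{equation}
H(xc)=I(x;xc)+\PP(x \neq 0)\chi.
\label{product}
\end{equation}

\subsection{An upper bound for $|A+B|$}

Let $a,a' \in A$ and $b \in B$ be independent and uniform, and put $d=a-a'$. The point $(ac,a'c)$ determines $dc$. Together with $d$ it determines $(a,a',c)$, unless $d=0$, which has probability $1/|A|$. Therefore
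$$H(d \mid dc) \geq H(d \mid ac,a'c) \geq 2\alpha+\chi-2\tau-o(\alpha).$$
Since $H(a'+b,a+b)=H(d)+H(a'+b \mid d) \geq H(d)+\beta$, it follows from this and \eqref{tight} that
\begin{equation}
\begin{split}
H(a'+b,a+b) &\geq I(d;dc)+2\alpha+\beta+\chi-2\tau-o(\alpha)
\\& \geq I(d;dc)+2\sigma-\alpha-o(\alpha).
\end{split}
\label{chain}
\end{equation}

Applying \eqref{use} with $V=A$ and $(P,Q)=(a',a)$ gives $I(d;dc) \geq \alpha-o(\alpha)$. So \eqref{chain} shows that $H(a'+b,a+b) \geq 2\sigma-o(\alpha)$. This permits a second application of \eqref{use}, with $V=A+B$ and $(P,Q)=(a'+b,a+b)$, which gives $I(d;dc) \geq \sigma-o(\alpha)$. The left hand side of \eqref{chain} is at most $2\sigma$, and thus
\begin{equation}
\sigma=\alpha+o(\alpha).
\label{sigma}
\end{equation}

\subsection{An upper bound for $|B \pm B|$}

By Lemma \ref{PR} and \eqref{sigma}, there is a set $X \subset A$ with $|X| \geq |A|/2$ and $\log|X+B+B| \leq \alpha+o(\alpha)$. Theorem \ref{thm:old} for the sets $X$, $B+B$ and $C$, followed by \eqref{tight}, gives
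$$3\alpha+\log|B+B|+\chi \leq 2\alpha+2\tau+o(\alpha) \leq 3\alpha+\beta+\chi+o(\alpha).$$
Using the first part of Lemma \ref{PR} as well, we obtain
\begin{equation}
\log|B \pm B| = \beta+o(\alpha).
\label{doubling}
\end{equation}

\subsection{An upper bound for $|AC|$}

Choose $s \in A+B$ for which the set $B'=\{b \in B: s-b \in A\}$ has size at least $|A||B|/|A+B|$. By \eqref{sigma}, $\log|B'| \geq \beta-o(\alpha)$. Let $b \in B$ and $b' \in B'$ be independent and uniform, and take
$$(P,Q)=(-b,\,s-b'-b), \qquad V=(-B) \cup (s-B-B).$$
The hypothesis of \eqref{use} holds because of \eqref{doubling}. Since $Q-P=s-b'$ lies in $A$, \eqref{use} and \eqref{product} give $\tau \geq \beta+\chi-o(\alpha)$. On the other hand $\tau \geq \alpha$, and \eqref{tight} implies that $2\tau \leq \alpha+\beta+\chi+o(\alpha)$. These three inequalities force
\begin{equation}
\tau=\alpha+o(\alpha), \qquad \beta+\chi=\alpha+o(\alpha).
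\label{tau}
\end{equation}

\subsection{Concluding the proof}

Apply Lemma \ref{PR} in the group $\mathbb C^*$. By \eqref{tau}, there is a set $X \subset A$ with $|X| \geq |A|/2$ and
\begin{equation}
\log|XCC| \leq \alpha+o(\alpha).
\label{XCC}
\end{equation}
Let $(a,b)$ be uniform in $X \times B$, and let $(a',b')$ be a conditionally independent copy of $(a,b)$ given $a+b$. Put $d=a-a'=b'-b$. By \eqref{sigma},
$$H(a',b,b')=H(a,b,a',b')=2H(a,b)-H(a+b) \geq \alpha+2\beta-o(\alpha).$$
Hence $H(b,b') \geq 2\beta-o(\alpha)$ and $H(a' \mid d) \geq H(a' \mid b,b') \geq \alpha-o(\alpha)$. As $\beta \gg_{\delta} \alpha$, the first of these bounds implies that $\PP(d=0)=o(1)$. It also allows us to apply \eqref{use} to $(b,b')$, and so \eqref{product} and \eqref{tau} give $H(dc) \geq \alpha-o(\alpha)$.

Finally, take
$$(P,Q)=(dc,ac), \qquad V=(B-B)C \cup AC.$$
By \eqref{doubling} and \eqref{tau}, $\log|V|=\alpha+o(\alpha)$. Moreover,
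$$H(P,Q)=H(dc,a'c) \geq H(dc)+H(a' \mid d) \geq 2\alpha-o(\alpha).$$
The difference $Q-P=a'c$ lies in $XC$. Applying \eqref{use} and \eqref{product} with a new independent element of $C$, we find that $\log|XCC| \geq \alpha+\chi-o(\alpha)$. Since $\chi \gg_{\delta} \alpha$, this contradicts \eqref{XCC}, and Theorem \ref{thm:main} follows. \qed

\section{Proof of Lemma \ref{key}} \label{sec:key}

Fix $\eps$. In this section, implied constants may depend on $\eps$ but never on $\ga$, and $\ga$ is taken to be sufficiently small in terms of $\eps$. Define
$$\eta:=\tfrac 12 \ga^{1/(\ga\eps)}, \qquad M:=\frac{4}{\ga\eta}.$$
Suppose for a contradiction that the lemma fails for $V$ and $Z$.

We may assume that $V$ and $Z$ lie in a number field $K$. Indeed, consider the $\mathbb Q$-algebra generated by $V \cup Z$ and the inverses of all non-zero numbers of the form $q-p$, $z$, $z-z'$ or $(q-p)z-(q'-p)z'$. By the Nullstellensatz it has a homomorphism to $\overline{\mathbb Q}$, and this preserves $|V|$, $|Z|$ and $T(V,Z)$.

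\subsection{Choosing an extremal pair}

Replace $V$ and $Z$ by non-empty subsets which maximise $T(V,Z)|V|^{-2-\ga\eps}|Z|^{-1-\ga\eps}$, and write $n=|V|$ and $T=T(V,Z)$. Since $r_p(w) \leq n$,
\begin{equation}
Mn^2|Z|<T \leq n^{2+\ga}|Z|, \quad \text{and so} \quad n^{\ga}>M.
\label{Tbig}
\end{equation}

Choose a random triple $(P,Q,Y) \in V \times V \times Z$ with $P \neq Q$, giving $(p,q,z)$ the probability $r_p((q-p)z)^{\ga}/T$. These probabilities all lie between $1/T$ and $n^{\ga}/T$. Put $W=(Q-P)Y$. Given $(P,W)$, the pair $(Q,Y)$ is uniform among the $r_P(W)$ representations of $W$. For $V' \subset V$ and $Z' \subset Z$, write $\omega(V')=|V'|/n$, $\omega(Z')=|Z'|/|Z|$ and
$$\mu(V'):=\frac{\PP(P \in V')+\PP(Q \in V')}{2}, \qquad e(V'):=\PP(P,Q \in V').$$

Let $\theta=\PP(P,Q \in V',\,Y \in Z' \mid P,W)$. The extremal choice of $V$ and $Z$ says that
\begin{equation}
\E\,\theta^{1+\ga}=\frac{T(V',Z')}{T} \leq \omega(V')^{2+\ga\eps}\omega(Z')^{1+\ga\eps}.
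\label{master}
\end{equation}
By Jensen's inequality,
\begin{equation}
\PP(P,Q \in V',\,Y \in Z')^{1+\ga} \leq \omega(V')^2\omega(Z').
\label{jensen}
\end{equation}
Taking $V'=V \setminus \{y\}$ and $Z'=Z$ gives $1-2(1+\ga)\mu(y) \leq (1-1/n)^2$. Removing one element of $Z$ instead gives $\PP(Y=z) \geq 1/((1+\ga)|Z|)$. Therefore, for all $V'$ and $Z'$,
\begin{equation}
\omega(V') \leq (1+2\ga)\mu(V'), \qquad \omega(Z') \leq 2\,\PP(Y \in Z').
\label{degree}
\end{equation}
It follows from \eqref{jensen} and \eqref{degree} that
$$e(V') \leq (1+2\ga)^2\mu(V')^{2-2\ga} \leq \mu(V')^2+O(\ga)\mu(V').$$
The quantity $e(V')-\mu(V')^2$ does not change when $V'$ is replaced by its complement, and so
\begin{equation}
e(V') \leq \mu(V')^2+O(\ga)\mu(V')(1-\mu(V')).
\label{expand}
\end{equation}

One more consequence of \eqref{master} is that $Y$ is not much more spread out than it is after conditioning on $(P,W)$. Let $(Q',Y')$ be a conditionally independent copy of $(Q,Y)$ given $(P,W)$.

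\begin{lemma} \label{spread}
Let $f:Z \rightarrow \mathbb R$ and let $m$ be a median of $f(Y)$. Then
$$\E|f(Y)-m| \ll \E|f(Y)-f(Y')|.$$
\end{lemma}

\begin{proof}
For $Z' \subset Z$, put $\theta=\PP(Y \in Z' \mid P,W)$ and $x=\E\min\{\theta,1-\theta\}$. The probability that exactly one of $Y,Y'$ lies in $Z'$ is $2\E\,\theta(1-\theta) \geq x$. By integrating over the sets $Z'=\{f>u\}$, it is enough to prove that
$$\min\{\PP(Y \in Z'),\PP(Y \notin Z')\} \ll x.$$
By symmetry we may assume that $z:=\omega(Z')$ satisfies $0<z \leq 1/2$. From \eqref{master}, $\PP(Y \in Z') \leq \E\,\theta^{1+\ga}+\E\,\theta(1-\theta) \leq z+x$. So it suffices to show that $x \gg z$.

Let $g_s(y)=1-y^{1+s}-(1-y)^{1+s}$. This function is concave in $y$, symmetric about $y=1/2$, and concave in $s$, with $g_0=0$. Applying \eqref{master} to $Z'$ and to its complement gives
$$g_{\ga}(x) \geq \E\, g_{\ga}(\theta) \geq g_{\ga\eps}(z) \geq \eps g_{\ga}(z)>0.$$
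For $0<y \leq 1/2$ we have $1-y^{\ga} \geq \ga/2$ and $(1-y)(1-(1-y)^{\ga}) \leq \ga y$, and hence $y(1-y^{\ga}) \leq g_{\ga}(y) \leq 3y(1-y^{\ga})$. If $x=tz$ with $0<t<1$, then $1-x^{\ga} \leq (1-z^{\ga})(1+2\log(1/t))$. Thus $\eps \leq 3t(1+2\log(1/t))$, and so $t \gg 1$.
\end{proof}

\subsection{Balls}

Let $v$ be a place of $K$. Put $\delta_v=1$ if $v$ is archimedean and $\delta_v=0$ otherwise. For $u \in \mathbb R$, we define the \textit{balls of level} $u$, together with a measure $\lambda_{v,u}$ on them. If $\delta_v=0$, they are the closed $v$-adic balls of radius $\exp(-u)$ in $K$, with counting measure. If $\delta_v=1$, we embed $K$ in $\mathbb C$ according to $v$ and take all closed discs of radius $\exp(-u)$, with Lebesgue measure on the centre divided by the area of the disc.

In both cases, the balls of level $u$ containing a given point have measure $1$. Those containing two given points $y \neq y'$ have measure
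\begin{equation}
\PP(v(y-y')+N_v \geq u),
\label{noise}
\end{equation}
where $N_v$ is an auxiliary random variable, independent of everything else. If $\delta_v=0$ then $N_v=0$. If $\delta_v=1$ then $\PP(N_v \geq t)$ is the proportion of a unit disc covered by its translate through distance $\exp(t)$. In this case $N_v \leq \log 2$ and $\PP(N_v<t) \leq \exp(t)$, so that always $\E|N_v| \leq 2\delta_v$.

A ball is \textit{proper} if it contains at least two points of $V$ but not all of them. We write $\int_v$ for integration over the proper balls at $v$ with respect to $d\lambda_{v,u}\,du$, and $\int:=\sum_v n_v\int_v$. Functions of subsets of $V$, such as $\mu$, $\omega$ and $e$, are evaluated on a ball $D$ via $D \cap V$, and the argument is often omitted.

Let $y,y',y'' \in V$ be distinct. By \eqref{noise},
\begin{equation}
\int_v 1_{\{y,y' \in D,\ y'' \notin D\}} \leq (v(y-y')-v(y-y''))_++2\delta_v.
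\label{triple}
\end{equation}
In particular, the proper balls have finite total measure. Again by \eqref{noise},
$$\int_v \left(1_{\{y,y' \in D\}}-1_{\{y,y'' \in D\}}\right)=v(y-y')-v(y-y'').$$
The product formula now shows that there is a number $\Omega$ such that
\begin{equation}
\int 1_{\{y,y' \in D\}}=\Omega \quad \text{for all distinct } y,y' \in V, \quad \text{and so} \quad \int e=\Omega.
\label{overlap}
\end{equation}

Let $m_v$ and $m_v'$ be medians of $v(Q-P)$ and $v(Y)$ respectively, and define
$$\xi_v:=v(Q-P)-m_v, \quad \zeta_v:=v(Y)-m_v', \quad \ell_v:=\E|\xi_v|+\delta_v, \quad L:=\sum_v n_v\ell_v.$$
Then $1 \leq L<\infty$, and $\xi_v+\zeta_v$ is a function of $W$. Since $Y/Y'=(Q'-P)/(Q-P)$, Lemma \ref{spread} gives
\begin{equation}
\E|\zeta_v| \ll \ell_v.
\label{zeta}
\end{equation}
Put $F_v(u):=\PP(v(Q-P)+N_v \geq u)$. Over all balls of level $u$, the functions $\mu$ and $\omega$ have integral $1$ and the function $e$ has integral $F_v(u)$. Moreover,
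\begin{equation}
\int_{-\infty}^{m_v}(1-F_v(u))\,du+\int_{m_v}^{\infty}F_v(u)\,du=\E|\xi_v+N_v| \leq 2\ell_v.
\label{F}
\end{equation}

A proper ball is called \textit{heavy} if $\mu(D) \geq \eta$, and \textit{light} otherwise. It is called \textit{deep} if its level exceeds $m_v+\ga^{-1/2}\ell_v$, and \textit{shallow} otherwise. Define
$$R:=\int_{\text{heavy}}(e-\mu^2)_++\int_{\text{light}}e, \qquad J:=\int_{\text{heavy, deep}}\mu^2+\int_{\text{light}}\omega^2.$$

\subsection{An upper bound for $R$}

We claim that
\begin{equation}
R \ll \ga^{1/4}(L+J).
\label{Rbound}
\end{equation}

By \eqref{expand}, $\mu(1-\mu) \leq 2(\mu-e)$. Use this and \eqref{F} on the levels below $m_v$, and use $\mu(1-\mu) \leq \mu$ on the remaining shallow levels. This gives
\begin{equation}
\int_{\text{shallow}}\mu(1-\mu) \ll \ga^{-1/2}L.
\label{shallow}
\end{equation}
Since $\eta \leq \ga$, both integrands in the definition of $R$ are $O(\ga\mu(1-\mu))$ by \eqref{expand}. The shallow balls therefore contribute $O(\ga^{1/2}L)$ to $R$.

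Now let $D$ be a deep ball at $v$, of level $m_v+t$, and let
$$Z_t:=\{z \in Z: v(z)-m_v'<-t/2\}.$$
From \eqref{degree}, \eqref{zeta} and Markov's inequality,
$$\omega(Z_t) \ll \ga^{1/2}, \qquad \int_0^{\infty}\omega(Z_s)\,ds \ll \ell_v, \qquad \int_{\text{deep}}\omega^2 \ll J.$$
Put $\theta_D=\PP(P,Q \in D \mid P,W)$. We cover the event $\{P,Q \in D\}$ by three parts.

The first is the part on which $Y \in Z_t$. By \eqref{jensen}, its probability is at most
$$(\omega(D)^2\omega(Z_t))^{5/6} \leq \omega(Z_t)^{1/2}\left(\omega(D)^2+\omega(D)\omega(Z_t)\right).$$
The integral of this over the deep balls is $O(\ga^{1/4}(J+L))$.

The second is the part on which $Y \notin Z_t$ and $\theta_D<\ga$. Here $\xi_v \geq t-\delta_v$ and $\zeta_v \geq -t/2$, and so $\xi_v+\zeta_v \geq t/4$. The last condition depends only on $W$. Conditioning on $(P,W)$, we see that this part has probability at most
$$\ga\,\PP(P \in D,\ \xi_v+\zeta_v \geq t/4).$$
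The integral of this is at most $4\ga\sum_v n_v\E|\xi_v+\zeta_v| \ll \ga L$.

The third is the part on which $\theta_D \geq \ga$. By \eqref{master}, its probability is at most
$$\ga^{-\ga}\,\E\,\theta_D^{1+\ga} \leq (1+O(\ga^{1/2}))\,\omega(D)^{2+\ga\eps}.$$
By \eqref{degree}, this is at most $\mu(D)^2+O(\ga^{1/2})\omega(D)^2$. If $D$ is light then it is $O(\ga\omega(D)^2)$, because $\omega(D)^{\ga\eps} \leq (2\eta)^{\ga\eps}=\ga$. The third part thus contributes $O(\ga^{1/2}J)$ to $R$, and \eqref{Rbound} is proved.

\subsection{A variance estimate}

For a probability measure $\pi$ on $V$, let $\pi^{(2)}(D)$ denote the sum of $\pi(y)\pi(y')$ over ordered pairs of distinct points $y,y' \in D \cap V$. By \eqref{overlap},
$$\int_{\text{heavy}}\pi(D)^2+\int_{\text{light}}\pi^{(2)}(D)=\Omega+\sum_{y \in V}\pi(y)^2\left(\int_{\text{heavy}}1_{\{y \in D\}}-\Omega\right).$$
For every $y' \neq y$, the last bracket is at most $\int_{\text{heavy}}1_{\{y \in D,\ y' \notin D\}}$. Since $\mu(y) \leq n^{\ga-1} \leq 1/2$, averaging over $y'$ with weights proportional to $\mu(y')$ bounds it by $2\int_{\text{heavy}}1_{\{y \in D\}}(1-\mu)$. Consequently, if $\pi$ is a random probability measure with
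\begin{equation}
\E\,\pi(y)^2 \leq \frac{4}{M}\mu(y)=\ga\eta\mu(y) \quad \text{for all } y \in V,
\label{atoms}
\end{equation}
then
\begin{equation}
\int_{\text{heavy}}\E\,\pi(D)^2+\int_{\text{light}}\E\,\pi^{(2)}(D) \leq \int e+R',
\label{var}
\end{equation}
where, by \eqref{shallow},
$$R':=2\ga\eta\int_{\text{heavy}}\mu(1-\mu) \ll \ga^{1/2}(L+J).$$

Let $\pi_0$ be the law of $P$, and let $\pi_1$ and $\pi_2$ be the conditional laws of $Q$ given $(P,W)$ and given $(P,Y)$ respectively. Each of $\mu,\pi_0$ and $\pi_2$ has atoms of mass at most $2n^{\ga-1} \leq 2/M$ and has mean at most $2\mu$, and so satisfies \eqref{atoms}. The same is true of \eqref{atoms} for $\pi_1$, since \eqref{Tbig} and \eqref{degree} give
$$\E\,\pi_1(y)^2=\E\,\frac{1_{\{Q=y\}}}{r_P(W)} \leq \frac{n|Z|}{T} \leq \frac{2\mu(y)}{M}.$$

First take $\pi=\mu$ in \eqref{var}. We obtain
$$\int_{\text{heavy}}(\mu^2-e)_++\int_{\text{light}}\mu^{(2)} \leq R+R'.$$
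A proper ball contains at least two points of $V$, so that $\omega^2 \leq 2\omega^{(2)} \ll \mu^{(2)}$. Also $\int_{\text{deep}}e \leq 2L$, by \eqref{F}. Hence
$$J \ll L+R+R' \ll L+\ga^{1/4}J.$$
As $J$ is finite and $\ga$ is small, we conclude that $J \ll L$, and therefore
\begin{equation}
R+R' \ll \ga^{1/4}L.
\label{Rfinal}
\end{equation}

Next let $i \in \{1,2\}$. Since $\E\,\pi_i+\pi_0=2\mu$, on every ball we have
$$\E(\pi_i-\mu)^2+(\pi_0-\mu)^2=\E\,\pi_i^2+\pi_0^2-2\mu^2.$$
Applying \eqref{var} to $\pi_i$ and $\pi_0$ shows that the integral of this over the heavy balls is at most $2(R+R')$. Let $\rho=\E(\pi_i \mid P)$ be the conditional law of $Q$ given $P$. Then $\E(\pi_i-\mu)^2=\E(\pi_i-\rho)^2+\E(\rho-\mu)^2$, and so
\begin{equation}
\int_{\text{heavy}}\left(\E(\pi_1-\rho)^2+\E(\pi_2-\rho)^2+\E(\rho-\mu)^2\right) \ll \ga^{1/4}L.
\label{varfinal}
\end{equation}

\subsection{An upper bound for the average height}

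Given $P$, let $Q_1,Q_2,\dots$ be independent samples from $\rho$, which are also independent of $(Q,Y)$. Define
$$G:=\sum_v n_v\,\E|v(Q_1-P)-v(Q_2-P)|=2\,\E\, h\left(\frac{Q_1-P}{Q_2-P}\right).$$
We will show that
\begin{equation}
G \ll \ga^{1/24}L.
\label{Gupper}
\end{equation}

Fix $v$. Write $\xi=\xi_v$, $\zeta=\zeta_v$ and $\xi^{(k)}=v(Q_k-P)-m_v$, and let $N,N'$ be independent copies of $N_v$. Put
$$s_v:=\int_{v,\text{ heavy}}\left(\E(\pi_1-\rho)^2+\E(\pi_2-\rho)^2\right), \qquad t_v:=\int_{v,\text{ light}}e.$$
Suppose that $X$ is an integrable real function of $N'$, $Q_1,\dots,Q_{k-1}$ and either $(P,W)$ or $(P,Y)$. We claim that
\begin{equation}
\left|\E|\xi+N-X|-\E|\xi^{(k)}+N-X|\right| \leq 2(s_v\E|X|)^{1/2}+4t_v.
\label{swap}
\end{equation}
To see this, use the identity $|x-X|=|x|+X-2\int_0^X 1_{\{x \geq t\}}\,dt$ and the fact that $\xi$ and $\xi^{(k)}$ have the same law. Given the variables on which $X$ depends, $Q$ has law $\pi_i$ (with $i=1$ or $2$) and $Q_k$ has law $\rho$. By \eqref{noise}, the difference in \eqref{swap} is therefore
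$$2\,\E\int_0^X\int 1_{\{P \in D\}}\left(\rho(D)-\pi_i(D)\right)d\lambda_{v,m_v+t}(D)\,dt.$$
Balls which are not proper contribute nothing, as $\rho(P)=\pi_i(P)=0$. The light balls contribute at most $4t_v$. The Cauchy-Schwarz inequality bounds the contribution of the heavy balls by $2(s_v\E|X|)^{1/2}$, and this proves \eqref{swap}.

Let $S_k=\sum_{l=1}^k(\xi^{(2l)}-\xi^{(2l-1)})$ and $\psi_k=\E|\zeta+S_k+N-N'|$. We pass from $\psi_k$ to $\psi_{k+1}$ by making two replacements,
$$\zeta=(\xi+\zeta)-\xi \quad \longrightarrow \quad (\xi+\zeta)-\xi^{(2k+1)} \quad \longrightarrow \quad \xi^{(2k+2)}+\zeta-\xi^{(2k+1)}.$$
The first is covered by \eqref{swap}, with the roles of $N$ and $N'$ exchanged, because $\xi+\zeta$ is a function of $W$. The second is covered by \eqref{swap} because $\zeta$ is a function of $Y$. If $k<j$ then $\E|X| \ll j\ell_v$ in both cases, by \eqref{zeta}. Since $\psi_0 \ll \ell_v$, it follows that
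$$\psi_j \ll \ell_v+j^{3/2}(s_v\ell_v)^{1/2}+jt_v.$$

On the other hand, given $(P,Y,N,N')$, the sum $S_j$ has $j$ independent symmetric terms. By symmetry, Khintchine's inequality and the Cauchy-Schwarz inequality,
$$\psi_j \geq \E|S_j| \gg j^{1/2}\,\E|\xi^{(1)}-\xi^{(2)}|.$$
Multiply these bounds by $n_v$ and sum over $v$. Using \eqref{Rfinal}, \eqref{varfinal} and the Cauchy-Schwarz inequality, we get $j^{1/2}G \ll L+j^{3/2}\ga^{1/8}L$. The choice $j=\lceil \ga^{-1/12} \rceil$ gives \eqref{Gupper}.

\subsection{An upper bound for $L$}

We next show that
\begin{equation}
L \ll 1+G.
\label{Lbound}
\end{equation}

Fix $v$, and let $D_0$ be a ball with $\mu(D_0)>1/2$ whose level $u_0$ is as large as possible. For $u<u_0$, the balls of level $u$ containing $D_0$ have measure at least $1-2\delta_v\exp(u-u_0)$, and every ball satisfies $1-e \leq 2(1-\mu)$. Therefore
\begin{align*}
\E|v(Q-P)+N_v-u_0|&=\int_{-\infty}^{u_0}(1-F_v(u))\,du+\int_{u_0}^{\infty}F_v(u)\,du
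\\& \leq 2\delta_v+2\int_{v,\ \mu>1/2}(1-\mu)+\int_{v,\ \mu \leq 1/2}e.
\end{align*}
Since $m_v$ is a median, the left hand side is at least $\E|\xi_v|-2\delta_v$. Summing over $v$,
\begin{equation}
L \leq 5+2\int_{\mu>1/2}(1-\mu)+\int_{\mu \leq 1/2}e.
\label{Lballs}
\end{equation}

For a ball $D$, define
$$U:=\PP(P,Q_1 \in D,\ Q_2 \notin D), \qquad U':=\PP(Q_1,Q_2 \in D,\ Q_1 \neq Q_2,\ P \notin D).$$
By \eqref{overlap} and \eqref{triple}, $\int U'=\int U \leq G+2$.

If $\mu(D) \leq 1/2$, then
$$e(D)=\E\,1_{\{P \in D\}}\rho(D) \leq 4U+\PP(\rho(D)>3/4) \leq 4U+16\,\E(\rho-\mu)^2.$$
Suppose instead that $\mu(D)>1/2$. The atoms of $\rho$ have mass at most $2n^{\ga-1}$, and so $\rho(D) \geq 1/4$ implies that $\rho^{(2)}(D) \geq 1/32$. Hence
\begin{align*}
1-\mu(D) &\leq \PP(P \notin D)+\PP(P \in D,\ Q \notin D)
\\& \leq 32U'+4U+\PP(\rho(D)<1/4) \leq 32U'+4U+16\,\E(\rho-\mu)^2.
\end{align*}
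Insert these two bounds into \eqref{Lballs} for the heavy balls and apply \eqref{varfinal}. For the light balls use \eqref{Rfinal}. The result is $L \ll 1+G+\ga^{1/4}L$, which gives \eqref{Lbound}.

Combining \eqref{Gupper} and \eqref{Lbound}, we now have
\begin{equation}
G \ll \ga^{1/24}.
\label{Gsmall}
\end{equation}

\subsection{A lower bound for the average height}

Let $P'$ be a conditionally independent copy of $P$ given $(Q_1,Q_2,Q_3)$. The probabilities of any two values $(p,q_1,q_2,q_3)$ with $p \notin \{q_1,q_2,q_3\}$ are within a factor $n^{8\ga}$ of each other. It follows that $\PP(P'=P) \leq n^{8\ga}/(n-3)$. Also $\PP(Q_k=Q_l) \leq 2n^{\ga-1}$ for $k \neq l$. So, with probability at least $1/2$, the five points $P,P',Q_1,Q_2,Q_3$ are distinct.

When this happens, the pairs
$$(1,1), \qquad \left(\frac{Q_1-P}{Q_3-P},\frac{Q_2-P}{Q_3-P}\right), \qquad \left(\frac{Q_1-P'}{Q_3-P'},\frac{Q_2-P'}{Q_3-P'}\right)$$
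are distinct solutions of the equation
$$\frac{Q_3-Q_2}{Q_1-Q_2}\,x+\frac{Q_1-Q_3}{Q_1-Q_2}\,y=1.$$
Each of the four ratios in these pairs has expected height $G/2$. Theorem \ref{BZ} therefore gives $2G \geq c_0/2$. This contradicts \eqref{Gsmall} when $\ga$ is sufficiently small, and Lemma \ref{key} is proved. \qed

\end{document}
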